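\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Exotic convex projective structures on finite covers]{Exotic convex projective structures on finite covers of hyperbolic 3-manifolds}
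\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hyperbolic 3-manifold has a finite cover whose fundamental group embeds in $\SL_4(\R)$ as a discrete Zariski dense subgroup. The embedding is the holonomy of a convex projective structure that cannot be deformed to the hyperbolic one. The same construction gives exotic Anosov representations in $\SO(4,1)$, $\SO(3,2)$ and $\SU(3,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A finitely generated subgroup of a semisimple Lie group is \emph{thin} if it meets two demands:
\begin{itemize}
\item a geometric one, that it be discrete, Zariski dense and of infinite covolume;
\item an arithmetic one, that it lie in a lattice.
\end{itemize}
Ballas \cite{Ballas} asks which abstract groups are thin in a given Lie group. Extending his work with Long \cite{BL}, he shows that the fundamental groups of many non-arithmetic hyperbolic $n$-manifolds are thin in $\SL_{n+1}(\R)$. Both papers meet the geometric demand by bending along a totally geodesic hypersurface \cite{JM}. Bending produces a non-hyperbolic \emph{convex projective structure}, that is, a description of the manifold as the quotient of a properly convex domain in $\R\mathrm{P}^n$ other than an ellipsoid.

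For a general closed hyperbolic 3-manifold even the geometric demand has been out of reach. There need not be any totally geodesic surface to bend along, and other deformations are scarce. Cooper, Long and Thistlethwaite \cite{CLT1,CLT2} found that at most 61 of some 4500 census manifolds deform in $\SL_4(\R)$, and Heusener and Porti \cite{HP} gave infinite families that do not. Kapovich \cite{Kap} studied the parallel problem in $\SO(4,1)$. The positive results concern special manifolds: flexible census examples \cite{CLT1,LR}, reflection groups \cite{ADLM,Lee}, and Gromov--Thurston manifolds \cite{MST}. Closest to the present work, Ballas, Danciger, Lee and Marquis \cite{BDLM} have announced that many Dehn fillings of suitable cusped manifolds carry a second convex projective structure, which does not come from a deformation. Our main result applies to every commensurability class.

\begin{theorem}\label{thm:main}
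Every closed hyperbolic 3-manifold has a finite cover $M'$ with a convex projective structure that is not hyperbolic. Its holonomy embeds $\pi_1M'$ in $\SL_4(\R)$ as a discrete Zariski dense subgroup. This structure and the hyperbolic one lie in different components of the space of convex projective structures on $M'$.
\end{theorem}

The proof treats four groups containing $\SO(3,1)^\circ$ at once.

\begin{theorem}\label{thm:four}
Let $H$ be one of $\SL_4(\R)$, $\SU(3,1)$, $\SO(4,1)^\circ$, $\SO(3,2)^\circ$. Every closed hyperbolic 3-manifold has a finite cover $M'$ with a projective Anosov representation $\pi_1M'\to H$ outside the component of $\Hom(\pi_1M',H)$ that contains the hyperbolic holonomy.
\end{theorem}

For instance, every cocompact lattice in $\SO(3,1)$ is virtually isomorphic to a convex cocompact subgroup of $\SO(4,1)$ whose limit set is a non-round 2-sphere. Theorem \ref{thm:main} settles the geometric demand, up to finite covers, for all closed hyperbolic 3-manifolds. We do not know whether the resulting groups can be placed in lattices, and we make no claim that they are thin.

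The representations are found by bifurcation, in the manner of Birkhoff and Lewis \cite{BiLe}, who found long periodic orbits near an elliptic fixed point. The role of the elliptic eigenvalue is played by an infinitesimal deformation twisted by a unitary character. An index theorem shows that such deformations exist. If a certain third order invariant, the \emph{twist}, is non-zero, then nearby characters of finite order give genuine representations of the corresponding cyclic covers. Most of the work lies in finding a cover in which the twist does not vanish.

\subsection*{Outline of paper}
Section \ref{sec:bif} defines the twist and proves the bifurcation criterion. Section \ref{sec:three} constructs a subgroup of infinite index that forces twisted deformations to exist. Section \ref{sec:link} describes how linking numbers respond when a generator is added to this subgroup. Section \ref{sec:cover} uses this to build a finite cover satisfying the criterion, and Section \ref{sec:proof} deduces the two theorems.

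\section{Bifurcating flat connections}\label{sec:bif}

In this section we give a cohomological criterion for the existence of small flat connections on cyclic covers. All manifolds are oriented.

Let $G=\SO(3,1)^\circ$ and let $H$ be as in Theorem \ref{thm:four}. The trace form $\langle\, ,\rangle$ splits the Lie algebra of $H$ as $\h=\g\oplus E$, with $[E,E]\subset\g$. The $G$-module $E$ is absolutely irreducible. In the four cases its signature is $(6,3)$, $(3,6)$, $(1,3)$ and $(3,1)$. What will matter is that the two numbers differ.

Over a hyperbolic 3-manifold, $\g$ and $E$ are flat bundles, and the Cartan involution gives them positive definite metrics. We write $\g_\chi$ and $E_\chi$ for their complexifications twisted by a character $\chi$ of the fundamental group. An integral class $\beta\in H^1$ and a non-zero scalar $x$ define a character $x^\beta$. We will use the following consequence of the Weitzenb\"ock formula.

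\begin{theorem}[\cite{MM,Rag}]\label{thm:gap}
Let $\chi$ be a unitary character of a complete hyperbolic 3-manifold. The Hodge Laplacian has a universal positive lower bound on $\g_\chi$-valued forms of every degree, and on sections of $E_\chi$.
\end{theorem}

Let $N$ be a closed hyperbolic 3-manifold and $\chi$ any character. By Zariski density $E_\chi$ has no cohomology in degrees $0$ and $3$. Hence $H^1(E_\chi)$, $H^2(E_\chi)$ and $H^1(E_{\chi^{-1}})$ have equal dimensions. Suppose that this dimension is one and that $\g_{\chi^2}$ is acyclic. Choose closed forms $u$ and $v$ spanning $H^1(E_\chi)$ and $H^1(E_{\chi^{-1}})$, solve $du_2=-\frac12[u,u]$ and $du_0=-[u,v]$, and put
\[
c=\int_N\big\langle v\wedge([v,u_2]+[u,u_0])\big\rangle .
\]
If these hypotheses hold and $c\neq0$, we say that $\chi$ has \emph{non-zero twist}.

To interpret $c$, let $\pi_1N$ scale two variables $\epsilon_1,\epsilon_2$ so that $\epsilon_1u+\epsilon_2v$ is equivariant. Then $c=0$ exactly when this first order deformation extends to an equivariant flat connection over $\C[\epsilon_1,\epsilon_2]/(\epsilon_1^3,\epsilon_2^2)$. This is a statement about $\pi_1N$, so it does not depend on the choices, and it can be tested on a triangulation. There the curvature of a 1-cochain $A$ on a triangle is
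\[
\log(e^{A_{01}}e^{A_{12}}e^{-A_{02}})=dA+B_2(A,A)+B_3(A,A,A)+\cdots
\]
with $B_j$ symmetric and multilinear. On cocycles, $2B_2$ represents the cup bracket. In place of $c$ we may therefore use
\begin{equation}\label{eq:twist}
\begin{gathered}
c=\big\langle v\cup\big(2B_2(v,u_2)+2B_2(u,u_0)+3B_3(u,u,v)\big)\big\rangle[N],\\
du_2=-B_2(u,u),\qquad du_0=-2B_2(u,v).
\end{gathered}
\end{equation}
In particular, non-zero twist is a Zariski open condition on the variety of characters with $\dim H^1(E_\chi)=1$.

Given $\chi$ and $\beta\in H^1(N;\Z)$, call $x$ a \emph{root} of $(\chi,\beta)$ if $H^1(N;E_{\chi x^\beta})\neq0$. The root is \emph{simple} if this space is one-dimensional and cup product with $\beta$ is non-zero on it. Finally, an $\h$-valued 1-form $A$ defines a connection $d+A$, and we put
\[
\CS(A)=\int\tfrac12\langle A\wedge dA\rangle+\tfrac16\langle A\wedge[A,A]\rangle .
\]

\begin{proposition}\label{prop:bif}
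Let $\beta\in H^1(N;\Z)$, and let $\chi$ be a character with $\chi^n=1$, where $4\mid n$. For odd $k$ let $R_k$ be the set of roots of $(\chi^k,\beta)$ on the unit circle. Suppose that
\begin{enumerate}[1.]
\item some $R_k$ is non-empty;
\item every $\nu\in R_k$ is simple, and $\chi^k\nu^\beta$ has non-zero twist;
\item no element of $R_k$, and no ratio of distinct elements of the same $R_k$, is a root of unity.
\end{enumerate}
Then there are flat connections $d+A$ on finite cyclic covers of $N$ for which $A$ is arbitrarily small in $C^1$, and $\CS(A)$ is arbitrarily small but not zero.
\end{proposition}

\begin{proof}
\emph{Step 1: choosing the cover.} The sets $R_k$ are finite, and $R_{-k}=R_k^{-1}$. Choose a homomorphism $\ell$ from the group they generate to $\R$ whose kernel is the torsion subgroup. Let $\mu$ maximize $\ell$ on their union. After scaling $\ell$ and replacing $\chi$ by an odd power, we may assume that $\mu\in R_1$ and $\ell(\mu)=1$. Then $|\ell|\le1$ on every $R_k$.

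Fix a small $\delta\neq0$. Implied constants below do not depend on $\delta$. By Kronecker's theorem there is a sequence of integers $m\to\infty$ along which
\[
\nu^m\to\exp\big(2\pi i(1+\delta)\ell(\nu)/n\big)\qquad\text{for all }\nu\in\textstyle\bigcup R_k .
\]
Let $x$ be the solution of $x^m=e^{2\pi i/n}$ nearest to $\mu$, so that $\arg(\mu/x)\sim2\pi\delta/(nm)$. Let $q$ be the order of the pair $(e^{2\pi i/n},x)$. It divides $nm$, and it tends to infinity because $\mu$ has infinite order.

We claim that for large $m$,
\begin{equation}\label{eq:sep}
|x^k-\nu|^{-1}=O(m)\qquad\text{if $k$ is odd, $k\not\equiv\pm1\bmod q$, and $\nu\in R_k$}.
\end{equation}
Taking $m$th powers proves this unless $\ell(\nu)\equiv k\bmod n$. In that case $\ell(\nu)=\pm1$ and $k\equiv\pm1\bmod n$, so $\nu=\mu^{\pm1}$ by the third hypothesis. Then $x^k/x^{\pm1}$ is a non-trivial $m$th root of unity, and \eqref{eq:sep} again holds.

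The character $\chi_*=\chi x^\beta$ defines a $\Z/q$-cover $\hat N$ of $N$, possibly disconnected. A form on $\hat N$ is a sum of Fourier modes $A_k$, $k\in\Z/q$, where $A_k$ is a form on $N$ twisted by $\chi_*^k$. We consider real coclosed 1-forms whose odd modes take values in $E$ and whose even modes take values in $\g$. The norm $\|A\|=\sum_k\|A_k\|_{H^3}$, built from Sobolev norms on $N$, controls products and the $C^1$ norm uniformly in $m$.

\emph{Step 2: reduction to one mode.} Let $\star$ be the Hodge star combined with the Cartan involution. The gradient of $\CS/q$ on our space is $\D A+\frac12P{\star}[A,A]$, where $\D=\star d$ and $P$ projects onto coclosed forms. The operator $\D$ is self-adjoint and preserves each mode.

On even modes $\|\D^{-1}\|=O(1)$, by Theorem \ref{thm:gap}. As a unitary character passes through a simple root in the direction $\beta$, exactly one eigenvalue of $\D$ crosses zero. Its speed is a non-zero multiple of $\int\langle v\wedge\beta\wedge u\rangle\neq0$. By \eqref{eq:sep} it follows that $\|\D^{-1}\|=O(m)$ on the odd modes $k\neq\pm1$. On the mode $k=1$ there is an eigenvalue $\lambda\sim\kappa\delta/m$, with $\kappa\neq0$ fixed, and the other eigenvalues are bounded away from zero. Let $u$ be a unit eigenvector for $\lambda$.

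Write $A=su+\bar s\bar u+A'$, with $A'$ orthogonal to $u$ and $\bar u$, and take $|s|^2\le4|\lambda/c|$. Here $c$ is the twist at $\chi\mu^\beta$, computed from a unit harmonic form and its conjugate. Thus $m|s|^2=O(\delta)$. Applying $\D^{-1}$ turns the vanishing of the $A'$-component of the gradient into a fixed point equation for $A'$ on a set
\[
\|A'_{\rm even}\|=O(|s|^2),\qquad\|A'_{\rm odd}\|=O(m|s|^3)=O(|\delta s|).
\]
In the norm $\|A'_{\rm odd}\|+\sqrt m\,\|A'_{\rm even}\|$ the map has Lipschitz constant $O(\sqrt m\,|s|)=O(\sqrt{|\delta|})$. So there is a unique solution $A'(s)$, depending smoothly on $s$. For large $m$ its even part is $s^2u_2+|s|^2u_0+\bar s^2\bar u_2+O(\delta|s|^2)$. Substituting gives
\[
\CS(A(s))/q=\lambda|s|^2+\tfrac12c|s|^4+O(\delta|s|^4),
\]
where $c$ is real by Stokes' theorem. Choose the sign of $\delta$ so that $\lambda c<0$. Then $\CS/c$ is negative when $|s|^2=|\lambda/c|$ and positive on the boundary of the disc. Its minimum gives a critical point $A$ of $\CS$ among coclosed forms, with $\CS(A)\neq0$ and $\|A\|=O(m^{-1/2})$.

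\emph{Step 3: flatness.} Being critical means that the curvature $F_A$ satisfies $\star F_A=d\phi$ for a section $\phi$. The Bianchi identity gives $|d^*d\phi|=O(|A||d\phi|)$. By Theorem \ref{thm:gap}, $\|d\phi\|_2^2=O(\|A\|_\infty\|d\phi\|_2^2)$. Hence $F_A=0$ for large $m$.

For a flat connection the integrand of $\CS$ is $-\frac1{12}\langle A\wedge[A,A]\rangle$. Since $\langle E,[E,E]\rangle=0$, this is pointwise $O(|s|^4)=O(m^{-2})$. Therefore $\CS(A)=O(1/m)$ on each component of $\hat N$, and it is non-zero on at least one of them.
\end{proof}

\section{Three crossing surfaces}\label{sec:three}

In this section we find a source of unitary roots. The first lemma adapts Lusztig's use of families of signature operators \cite{Lus}. We abbreviate $z_1^{\alpha_1}z_2^{\alpha_2}z_3^{\alpha_3}$ to $z^\alpha$.

\begin{lemma}\label{lem:index}
Let $N$ be closed and hyperbolic, let $\alpha_1,\alpha_2,\alpha_3\in H^1(N;\Z)$ have non-zero product, and let $\chi$ be unitary. Then $H^1(N;E_{\chi z^\alpha})\neq0$ for some $z\in(S^1)^3$.
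\end{lemma}

\begin{proof}
Using $\star$, form the odd signature operators with coefficients in $E_{\chi z^\alpha}$. They are a family of self-adjoint elliptic operators over $(S^1)^3$, with kernels $H^0\oplus H^2$. Let $E_\pm$ be the eigenbundles of the Cartan involution. The symbol is that of the usual odd signature operator with coefficients in $(E_+-E_-)\otimes\chi z^\alpha$. Real bundles on a 3-manifold have no rational Pontryagin classes. So by the index theorem for self-adjoint families \cite[\S3]{APS}, the Chern character of the index in $K^1((S^1)^3)$ integrates to a non-zero constant times
\[
(\dim E_+-\dim E_-)\,(\alpha_1\cup\alpha_2\cup\alpha_3)[N]\neq0 .
\]
Hence some operator of the family is not invertible.
\end{proof}

Now let $M=\HH^3/\Gamma$ be closed, and write $M_K=\HH^3/K$ for $K\subset\Gamma$. We need three known results.

\begin{itemize}
\item $M$ virtually fibers, and convex cocompact subgroups of $\Gamma$ are separable and are virtual retracts \cite{Agol,HW}.
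\item Every class in $H_2(M;\Q)$ has a positive multiple represented by a connected immersed quasi-Fuchsian surface with Zariski dense group. Indeed, by \cite[Cor.~1.1, Thms.~2.9 and 2.10]{LM} the surface can be made to carry every closed geodesic whose complex length is close to a given large real number. By mixing of the frame flow, some of these lengths are not real.
\item Let $A,Q\subset\Gamma$ be convex cocompact, let $C=A\cap Q$, and let $r$ be large. There are finite index subgroups $A'$ and $Q'$ containing $C$ that generate a convex cocompact group $A'*_CQ'$. In its quotient manifold the $r$-neighborhoods of the convex cores of $A'$ and $Q'$ are embedded, and they meet only in the piece corresponding to $C$ \cite[\S\S2, 4, 5]{BC}.
\end{itemize}

A finite cover that retracts onto a surface subgroup has non-zero triple cup product. So we may assume from now on that $M$ has non-zero triple cup product and fibers over the circle, with class $\xi\in H^1(M;\Z)$.

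\begin{proposition}\label{prop:K}
There is a convex cocompact subgroup $K=K_0*Q_0$ of $\Gamma$, with $Q_0$ a closed surface group, such that
\begin{enumerate}[1.]
\item some $\alpha_1,\alpha_2,\alpha_3\in H^1_c(M_K;\Z)$ have non-zero product;
\item $H_2(K;E_\chi)=0$ for every unitary character $\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose Zariski dense quasi-Fuchsian surfaces $S_1,S_2,S_3$ whose dual classes $[S_i]\in H^1(M)$ have non-zero product. For $j=1,2,3$ we construct a convex cocompact group $A_j$ and classes $\alpha_1,\dots,\alpha_j\in H^1_c(M_{A_j})$ such that
\[
\alpha_1\cdots\alpha_j\,[S_{j+1}]\cdots[S_3]\neq0,\qquad H_3(A_j;\Q)=0,\qquad H_2(A_j;E\otimes U)=0
\]
for all finite dimensional unitary representations $U$. Note that a Zariski dense group has no invariant vectors in $E\otimes U$. So we may start with $A_1=\pi_1S_1$.

Suppose $A_j$ is given. The pullback of $[S_{j+1}]$ is a locally finite sum over the elevations of $S_{j+1}$ to $M_{A_j}$. Choose an elevation that makes a non-zero contribution to the product. Its group is $C=A_j\cap Q$, for a conjugate $Q$ of $\pi_1S_{j+1}$. If the elevation is closed, let $\alpha_{j+1}$ be its dual class and put $A_{j+1}=A_j$.

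Otherwise $C$ is finitely generated and free. We may replace $Q$ by a finite index subgroup so that $C$ is carried by a subsurface $\Sigma$ each of whose complementary components has Zariski dense group. To do this, adjoin to $C$ a Zariski dense Schottky subgroup of $Q$ placed deep inside each funnel, and apply Scott's theorem \cite{Scott} to the result. The property persists in further covers to which $\Sigma$ lifts.

Let $A_{j+1}=A_j'*_CQ'$, with $r$ so large that the two neighborhoods contain the supports of the $\alpha_i$ and the surface $S'$ of $Q'$. Pull the old classes back to $A_j'$, extend them by zero, and let $\alpha_{j+1}$ be dual to $S'$. The new product equals the contribution of the chosen elevation. The Mayer--Vietoris sequence gives $H_3=0$. Shapiro's lemma gives $H_2(A_j';E\otimes U)=0$, and excision and duality give
\[
H_2(A_{j+1},A_j';E\otimes U)=H_2(S',\Sigma;E\otimes U)=H^0(S'\setminus\Sigma;E\otimes U)=0 .
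\]
This completes the induction.

The group $K_0=A_3$ has infinite index. Let $Q_0$ be a conjugate of $\pi_1S_1$ whose limit set lies in a very small disc in the domain of discontinuity of $K_0$, and apply Klein's combination theorem.
\end{proof}

Fix $K$, and a compact core $X\subset M_K$ containing the supports of the $\alpha_i$. It is the boundary connected sum of a core for $K_0$ with $S\times[0,1]$, where $\pi_1S=Q_0$ and $S$ is a component of $\partial X$. Let $\beta$ be dual to a copy of $S$ pushed into $X$. The classes $\alpha_i$ and $\beta$ extend by zero to any cover of $M$ in which $X$ embeds.

Since $X$ is not a handlebody, the image in $K$ of each boundary group contains a closed surface group. Such a group is quasi-Fuchsian, so it cannot lie in the fiber group. Hence $\xi$ is non-zero on every component of $\partial X$.

\section{Linking numbers in covers}\label{sec:link}

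In this section we show that linking numbers of cycles in $X$ can be altered by changing the ambient cover far from $X$.

Let $\K$ be the set of convex cocompact subgroups of $\Gamma$ that are free products of $K$ with a free group, and in whose covers $X$ embeds. For $K'\in\K$ and subgroups $K_n\supset K'$, write $K_n\to K'$ if every compact subset of $M_{K'}$ embeds in $M_{K_n}$ for large $n$. By separability there are such sequences with $K_n$ of finite index. Klein's theorem gives others. Suppose that $w_n\in\Gamma$ and $w_n^{-1}$ move a base point of $\HH^3$ towards points of the domain of discontinuity $\Omega(K')$ that lie in different $K'$-orbits. Then $K_n=K'*\langle w_n\rangle$ lies in $\K$ for large $n$, and $K_n\to K'$.

\subsection{Coefficients twisted by the fibration}
Let $\F$ be the field of complex Puiseux series in $t$. Each computation below takes place in a finite extension of $\C((t))$, which is complete. Write $\g\otimes\C=\fa\oplus\bar\fa$ with $\fa=\mathfrak{sl}_2(\C)$. Let $W$ be one of the local systems
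\[
E\otimes t^\xi,\qquad\fa\otimes t^{2\xi},\qquad\bar\fa\otimes t^{2\xi}
\]
over $\F$. Put $e=1$ in the first case and $e=2$ in the others.

Consider the suspension flow of the pseudo-Anosov monodromy. The fibration lifts to a Lipschitz \emph{height} function on $\HH^3$, which increases at unit speed along the flow. So orbits are uniform quasi-geodesics, and no point at infinity is both a forward and a backward endpoint. Give the fibers of $W$ valuations such that transport along the flow for time $s$ adds $es$.

On a cover of $M$ we use chains and cochains whose valuations tend to infinity outside compact sets. As in Novikov homology, sweeping a chain forward for all time defines a chain contraction $h$. Sweeping backward does the same for $W^*$. The operator $h$ is bounded, and modulo any given power of $t$ it moves supports a bounded distance, uniformly in the cover. By Poincar\'e duality the cochain complexes have contractions with the same properties.

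For compact 1-cycles $a$ and $b$ in general position in $M_{K'}$, with coefficients in $W$ and $W^*$, put $\lk_{K'}(a,b)=h(a)\cdot b$. This is a sum over flow segments from $a$ to $b$. A segment lifted to $\HH^3$ has a \emph{weight} in $W\otimes W^*$, the signed tensor product of the coefficients at its ends. It contributes the contraction of its weight, whose valuation is at least $e$ times its duration, up to a bounded error.

\begin{lemma}\label{lem:flux}
Let $K'\in\K$, let $\N\subset\HH^3$ be a metric neighborhood of its convex hull, and let $0\neq\theta\in H_1(K';W)\otimes H_1(K';W^*)$. There are linear maps $\varphi:H_1(K';W)\to W$ and $\varphi^*:H_1(K';W^*)\to W^*$ with $(\varphi\otimes\varphi^*)\theta\neq0$ and with the following property. For each non-zero $\vartheta\in W\otimes W^*$ there is a sequence $K_n=K'*\langle w_n\rangle\to K'$ in $\K$, with $\xi(w_n)\to\infty$, such that:
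\begin{enumerate}[1.]
\item The contraction of $(1\otimes w_n)\vartheta$ has valuation $e\xi(w_n)+O(1)$.
\item Let $\tilde a,\tilde b$ be the preimages of cycles $a,b$ in $\N/K'$. The weights of the flow segments from $\tilde a$ to $w_n\tilde b$ add up to $\pm\varphi(a)\otimes w_n\varphi^*(b)$, with a sign depending only on $n$.
\item For $g\in K_n\setminus K'$, a flow segment from $\N$ to $g\N$ has duration at least $\xi(w_n)-O(1)$. The duration is at least $2\xi(w_n)-O(1)$ unless $g\in K'w_nK'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: fluxes.} Give the lifted fibers their singular flat metrics, and fix a radius $r$ that is large compared with the quasi-geodesic constants. Let $P$ be the union of the forward orbits of points of $\N$.

Take $y\in P$ very far from $\N$, and let $B$ be the disc of radius $10r$ about $y$ in its fiber. The backward orbits of the points of $P\cap B$ all follow the geodesic from $y$ to $\N$. So they stay a bounded distance apart for a very long time. The backward flow expands the stable direction, so $P\cap B$ lies in a very thin neighborhood of a single unstable leaf, possibly singular.

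Let $\sigma$ be a non-singular stable segment of length $2r$ that crosses this neighborhood at its midpoint. Its ends lie outside $P$. Hence the \emph{flux}
\[
\varphi_\sigma(a)=h(\tilde a)\cdot\sigma\in W
\]
depends only on the homology class of $a$, and is unchanged when $\sigma$ is moved slightly. Moreover, every orbit from $\N$ that lies in the weak stable leaf of $\sigma$ crosses $\sigma$. Indeed, its forward endpoint forces it to pass within bounded distance of the midpoint.

Suppose that all fluxes of $a$ vanish. Then on each such disc $h(\tilde a)$ is the jump of a unique $W$-valued function that vanishes outside the thin neighborhood. By uniqueness these functions fit together $K'$-equivariantly. They define a 3-chain whose boundary agrees with $h(a)$ outside a compact subset of $M_{K'}$. Subtracting this boundary from $h(a)$ shows that $a$ bounds a compactly supported chain.

So fluxes separate the points of $H_1(K';W)$. Reversing time, fluxes through unstable segments separate the points of $H_1(K';W^*)$. We choose $\varphi=\varphi_\sigma$ and $\varphi^*=\varphi^*_{\sigma'}$ with $(\varphi\otimes\varphi^*)\theta\neq0$.

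\emph{Step 2: the elements $w_n$.} Thicken $\sigma$ to a narrow rectangle of parallel segments, and let $I$ be the interval of weak stable leaves through it. Let $\gamma\in\Gamma$ translate a non-singular orbit $\tilde\gamma$ forward. Let $T$ be the set of $g\in\Gamma$ such that the weak stable leaf of $g\tilde\gamma$ belongs to $I$. It is non-empty because leaves are dense.

We claim that $T$ is Zariski dense in $G$. It is invariant under the semigroup of elements that carry $I$ into itself. This semigroup contains a forward translation along every periodic orbit through the rectangle. If it were not Zariski dense, the forward endpoints of the leaves in $I$ would lie on an invariant round circle. The weak unstable leaf of one of these periodic orbits would then have that circle as its limit set. By \cite{Ratner,Shah}, either the $\Gamma$-orbit of the circle is dense in the space of circles, or its stabilizer is a cocompact Fuchsian group. In the first case two translates of the leaf would cross. In the second the backward endpoint of one translate would be a forward endpoint of another. Both are impossible, which proves the claim.

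Define $T'$ in the same way from $\sigma'$, using weak unstable leaves. Since $W$ is irreducible, there are $g\in T$ and $g'\in T'$ such that $(1\otimes gg'^{-1})\vartheta$ has non-zero contraction. Put $w_n=g\gamma^ng'^{-1}$. By the Cayley--Hamilton theorem, the contraction of $(1\otimes w_n)\vartheta$ is non-zero for infinitely many $n>0$. We pass to this subsequence. After division by $t^{e\xi(w_n)}$ the contractions lie in a fixed finite dimensional complex subspace of $\F$. Only finitely many valuations occur in such a subspace, which gives the first assertion.

The limit points $g\gamma^+$ and $g'\gamma^-$ lie in $\Omega(K')$, because they lie in the shadows of points far from $\N$. They are in different orbits, being a forward and a backward endpoint. Hence $K_n\to K'$.

\emph{Step 3: counting segments.} Take a fiber disc centered on $g\tilde\gamma$, halfway between $\N$ and $w_n\N$. Every flow segment from $\N$ to $w_n\N$ crosses it. In this disc, the forward sweep of $\tilde a$ lies very close to the unstable leaf through the center. Its flux is $\pm\varphi(a)$, since both fluxes count the orbits from $\tilde a$ in the same weak stable leaf. Likewise the backward sweep of $w_n\tilde b$ lies very close to the stable leaf and has flux $\pm w_n\varphi^*(b)$. Their intersection number is the product of the fluxes, which is the second assertion.

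Finally, write an element of $K_n$ as a reduced word. A quasi-geodesic from $\N$ to the corresponding translate follows, for each letter $w_n^{\pm1}$, a translate of the passage from $\N$ to $w_n^{\pm1}\N$. The height changes there by $\pm\xi(w_n)+O(1)$. Along a flow segment the height increases, so all the signs are positive, and the third assertion follows.
\end{proof}

\subsection{Adjoint coefficients}
For the untwisted bundle $\g_\C=\g\otimes\C$ we use square summable cochains instead. By Theorem \ref{thm:gap}, on every cover of $M$ a finitely supported 2-cocycle has a square summable primitive, unique up to a coboundary and with a uniform bound. If $K_n\to K'$, the primitives can be chosen to converge on finite sets: cut off the primitive on $M_{K'}$ far away, and correct the small error on $M_{K_n}$.

Identifying compact 1-cycles with compactly supported 2-cocycles, let $\lk_{K'}(F,F')$ be the value on $F'$ of the primitive of $F$. The difference $\lk_{K_n}-\lk_{K'}$ is a symmetric bilinear form on $H_1(K';\g_\C)$. The kernel in the next proof is the one in Riera's formula for the Weil--Petersson pairing \cite{Riera}.

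\begin{lemma}\label{lem:adjoint}
Let $K'\in\K$ and $0\neq F\in H_1(K';\g_\C)$. There is a sequence $K_n\to K'$ in $\K$ with $(\lk_{K_n}-\lk_{K'})(F,F)\neq0$ for all $n$.
\end{lemma}

\begin{proof}
We ignore universal non-zero constants, and first take $F\in H_1(K';\fa)$. Regard $\fa$ as the space of quadratic vector fields in a variable $y$. A geodesic line $l$ from $a$ to $b$ determines the field $Y_l=(y-a)(y-b)/(a-b)$ and the quadratic differential $\Theta_l=Y_l^{-2}$.

A closed geodesic with coefficient $Y_l$ is a cycle. Its pairing with $H^1(K';\fa)$ is the variation of its complex length. Lengths detect infinitesimal deformations of an irreducible representation, so these cycles span $H_1(K';\fa)$. We may thus lift $F$ to a sum $\sum_lc_l\,l\otimes Y_l$ over finitely many orbits of axes. Put $\Theta=\sum_lc_l\Theta_l$ on $\Omega(K')$. The variation of the corresponding combination of lengths under a Beltrami differential is its pairing with $\Theta$. All of $H^1(K';\fa)$ comes from Beltrami differentials on $\Omega(K')$ \cite{Marden}, so $\Theta\neq0$.

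Next we write down a primitive. Let $\zeta$ be the projection from $\HH^3\setminus l$ to the sphere at infinity along geodesics normal to $l$, and let
\[
\omega_l=(y-\zeta)^2\,\Theta_l(\zeta)\,d\zeta .
\]
This $\fa$-valued 1-form depends equivariantly on $l$. For $l=(0,\infty)$ it equals $-2y\,d\zeta/\zeta+d(\zeta-y^2/\zeta)$, so as a current $d\omega_l$ is dual to $l\otimes Y_l$. At distance $r$ from $l$ both the vector field and $d\zeta$ have size $O(e^{-r})$, so $|\omega_l|=O(e^{-2r})$.

Groups in $\K$ have critical exponent less than $2$. Hence the sum of the $c_l\omega_l$ over an orbit of such a group converges, and is $O(e^{-2r})$ at distance $r$ from the convex core. It is therefore square integrable at infinity, and it computes $\lk$. A line $l'$ whose endpoints $a',b'$ are close to a point $p$ away from $l$ contributes
\[
\int_{l'}\langle\omega_l,Y_{l'}\rangle=\int_{a'}^{b'}Y_{l'}\Theta_l\,d\zeta\sim(b'-a')^2\,\Theta_l(p).
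\]

Choose $p,q\in\Omega(K')$ in different orbits with $\Theta(p)\Theta(q)\neq0$. By mixing of the frame flow there are elements $w_n(y)=p_n+\kappa_n/(y-q_n)$ of $\Gamma$ with $p_n\to p$, $q_n\to q$ and $\kappa_n\to0$, and with $\arg\kappa_n$ tending to any prescribed value. Let $K_n=K'*\langle w_n\rangle$. For $l'=w_nl''$ we have $(b'-a')^2\sim\kappa_n^2\Theta_{l''}(q)$. So the double cosets of $w_n$ and $w_n^{-1}$ each contribute $\kappa_n^2\Theta(p)\Theta(q)(1+o(1))$. Each further letter $w_n^{\pm1}$ contributes a factor $O(|\kappa_n|^2)$, because the squared spherical derivatives of the elements of $K'$ are summable on $\Omega(K')$. Thus
\[
(\lk_{K_n}-\lk_{K'})(F,F)=\kappa_n^2\Theta(p)\Theta(q)+o(|\kappa_n|^2).
\]

In general $F$ has components in the orthogonal summands $\fa$ and $\bar\fa$. The difference is then $C_1\kappa_n^2+C_2\bar\kappa_n^2+o(|\kappa_n|^2)$, where we can arrange $(C_1,C_2)\neq(0,0)$. A suitable limiting argument for $\kappa_n$ makes it non-zero.
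\end{proof}

\section{Choosing the cover}\label{sec:cover}

In this section we construct a finite cover that satisfies the hypotheses of Proposition \ref{prop:bif}. We first express its roots in terms of linking numbers.

Let $K'$ belong to $\K$, or be a finite index subgroup containing $K$ in whose cover $X$ embeds. Let $Y$ be the closure of $M_{K'}\setminus X$. Since $\xi$ is non-zero on each component of $\partial X$, the only cohomology of $\partial X$ with coefficients in $W$ is $V=H^1(\partial X;W)$. Since $M_{K'}$ is acyclic, the Mayer--Vietoris sequence shows that $X$ and $Y$ have cohomology only in degree one, and that
\[
V=L_X\oplus L,\qquad L_X=H^1(X;W),\quad L=L_W(K')=H^1(Y;W).
\]

The complements of $L_X$ in $V$ form an affine space. Fix cycles $a_i,b_j$ giving bases of $H_1(X;W)$ and $H_1(X;W^*)$. Then the numbers $\lk_{K'}(a_i,b_j)$ are affine coordinates of $L$. Indeed, $L$ is spanned by the classes dual to $h(a_i)\cap\partial X$. For two covers, the chains $h(a_i)\cap X$ differ by an element of $H_2(X,\partial X;W)=L_X$, which is determined by its intersections with the $b_j$. In particular, $K_n\to K'$ implies that $L_W(K_n)\to L_W(K')$ in the $t$-adic topology.

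\begin{corollary}\label{cor:move}
Let $K'\in\K$.
\begin{enumerate}[1.]
\item Let $\Phi$ be an algebraic function with non-zero differential at $L_W(K')$. There is a sequence $K_n=K'*\langle w_n\rangle\to K'$, with $\xi(w_n)\to\infty$, along which the change in $\Phi$ has valuation $e\xi(w_n)+O(1)$. For the systems with $e=2$, the change in $L$ along the same sequence has valuation at least $2\xi(w_n)-O(1)$.
\item There is a sequence $K_n\to K'$ in $\K$ with $L_W(K_n)$ outside any given proper subvariety.
\end{enumerate}
\end{corollary}

\begin{proof}
The differential of $\Phi$ is a non-zero tensor $\theta\in H_1(K;W)\otimes H_1(K;W^*)$. It remains non-zero for $K'$, of which $K$ is a free factor. The first statement follows from Lemma \ref{lem:flux} with $\vartheta=(\varphi\otimes\varphi^*)\theta$.

For the second, consider the groups of $\K$ containing $K'$ in whose covers a given compact subset of $M_{K'}$ embeds. Suppose a non-zero polynomial vanishes on all their subspaces $L_W$, and take one of least degree. Its differential is non-zero at one of them, contradicting the first statement.
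\end{proof}

We now twist by $z^\alpha x^\beta$, which does not affect $Y$. Let $\mathcal U$ be the set of $z\in(\F^\times)^3$ for which $H_2$ and $H^2$ of $X$ vanish with coefficients in $W\otimes z^\alpha$. It is Zariski open and contains $1$. For $z\in\mathcal U$, the space $L_X(z)=H^1(X;W\otimes z^\alpha)$ is a half-dimensional subspace of $V$.

Write $V=V'\oplus V''$, where $V'=H^1(S;W)$ has dimension $d>0$. Twisting by $x^\beta$ applies to $L_X(z)$ the map $g_x$ that multiplies $V'$ by $x$. The twisted cohomology of $M_{K'}$ is therefore the kernel and cokernel of $L\oplus g_xL_X(z)\to V$. Let $\Delta(L;z,x)$ be the determinant of this map, a polynomial in $x$ of degree at most $d$. For $W=E\otimes t^\xi$ and a finite cover, its zeros in $\F^\times$ are the roots of $(t^\xi z^\alpha,\beta)$. Simple zeros are simple roots, since differentiating the coboundary in $x$ gives cup product with $\beta$.

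\begin{lemma}\label{lem:generic}
For $L$ in a non-empty Zariski open set, the following hold.
\begin{enumerate}[1.]
\item $\Delta(L;1,x)$ has $d$ distinct non-zero zeros $x_1,\dots,x_d$. As functions of $L$ they have independent differentials.
\item The set of $z\in\mathcal U$ with $\Delta(L;z,\cdot)\equiv0$ has codimension at least two.
\item If $z\in\mathcal U$ and $\Delta(L;z,1)=0$, then $\partial_z\Delta(L;z,1)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection $L_X(z)\to V'$ is onto, because $Q_0$ is a free factor of $K$. Also $L_X(z)\cap V'=0$, because another boundary component carries $Q_0$. So $L_X(z)$ is spanned by a subspace $L_0\subset V''$ and vectors $e_i+f_i$, where the $e_i$ are a basis of $V'$ and the $f_i\in V''$ are independent modulo $L_0$.

Let $J$ be an endomorphism of $V'$. Let $L$ be spanned by the $Je_i+f_i$ and a complement of $L_0+\langle f_i\rangle$ in $V''$. Then $\Delta$ is a non-zero multiple of $\det(x-J)$. So the zeros can be prescribed freely, which gives the first statement. It also shows that the top and bottom coefficients of $\Delta$ cut out distinct Schubert divisors in the Grassmannian. These are irreducible, and the second statement follows by counting dimensions.

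The singular set of a Schubert divisor has codimension four. By Kleiman's theorem \cite{Kleiman}, the map $z\mapsto L_X(z)$ misses that set and is transverse to the divisor, for generic $L$. This is the third statement.
\end{proof}

From now on $x_1,\dots,x_d\in\F$ are the zeros for $W=E\otimes t^\xi$.

\begin{proposition}\label{prop:cover}
There is a finite cover $N$ of $M$ containing $X$ such that
\begin{enumerate}[1.]
\item the conclusions of Lemma \ref{lem:generic} hold for all three systems $W$;
\item no $x_i$, and no $x_i/x_j$ with $i\neq j$, is a constant times a power of $t$;
\item $\g\otimes t^{2\xi}x_i^{2\beta}$ is acyclic for each $i$;
\item each character $t^\xi x_i^\beta$ has non-zero twist.
\end{enumerate}
\end{proposition}

\begin{proof}
We achieve the conditions one at a time for a group $K'\in\K$, at each stage replacing $K'$ by a late term of a sequence $K_n\to K'$. Once a condition holds it persists along every such sequence, including sequences of finite index subgroups. For the first three conditions this follows from the convergence of the $L_W$, and for the fourth it is shown below. Separability then provides $N$.

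The first condition is achieved by Corollary \ref{cor:move}(2). If some $x_i$ or $x_i/x_j$ is a monomial, Corollary \ref{cor:move}(1) adds to it a non-zero term of higher order. This gives the second condition. The third says that $x_i^2$ is not a zero of $\Delta$ for either system with $e=2$. If it is, apply Corollary \ref{cor:move}(1) to $\Phi=x_i$. Then $x_i^2$ moves at order $\xi(w_n)+O(1)$. The other zero is simple, so it moves only at order $2\xi(w_n)-O(1)$, and the two separate.

It remains to treat the twist of a given root $x_i$.

\emph{Step 1: the twist of an infinite cover.} For $K'\in\K$ satisfying the first three conditions, we can choose $u$, $v$ and $u_2$ as in \eqref{eq:twist}, with valuations tending to infinity outside compact sets. (For $v$, note that the subspaces $L$ and $L_X$ for $W^*$ are the annihilators of those for $W$.) Write
\[
F=2B_2(u,v)=\sum_rF_rt^r .
\]
Each $F_r$ is a finitely supported cocycle with values in the untwisted bundle $\g_\C$. Define $u_0$ by taking square summable primitives term by term. Then \eqref{eq:twist} defines $c\in\F$, and each coefficient of $c$ is a finite sum.

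Let $K_n\to K'$. By the Mayer--Vietoris sequence and the contraction $h$, the complexes containing $u$, $v$ and $u_2$ are equivalent, with uniform bounds, to the finite complexes $L\oplus g_xL_X\to V$. These converge and have constant rank. So we can choose $u$, $v$ and $u_2$ on $M_{K_n}$ to agree with those on $M_{K'}$, modulo any given power of $t$, for large $n$. The same then holds for $F$. A given coefficient of $c$ thus changes only through $u_0$, whose coefficients converge on finite sets. Hence the condition $c\neq0$ persists.

The change in $u_0$ is, to the order that matters, a cocycle $\eta$ on a large compact core of $M_{K'}$. It changes $c$ by $\langle v\cup[u\cup\eta]\rangle=\pm\langle\eta\cup F\rangle$. Suppose that the class of $F$ is non-zero, and let $F_s$ be the first coefficient that is non-zero in $H^2_c(M_{K'};\g_\C)=H_1(K';\g_\C)$. For large $n$, the coefficient of $t^{2s}$ in $c$ then changes by exactly
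\[
\pm(\lk_{K_n}-\lk_{K'})(F_s,F_s).
\]
So if $c=0$ for $K'$, Lemma \ref{lem:adjoint} makes it non-zero.

\emph{Step 2: making the class of $F$ non-zero.} On $Y$, the classes of $u$ and $v$ are dual to the sweeps of non-zero classes $a\in H_1(X;W)$ and $b\in H_1(X;W^*)$. Apply Lemma \ref{lem:flux} to $\theta=a\otimes b$. Choose $Z\in\g$ with $[Z,\varphi(a)]\neq0$, and take $\vartheta=[Z,\varphi(a)]\otimes\varphi^*(b)$. The classes $a_n,b_n$ belonging to $K_n$ converge to $a,b$.

Let $\eta\in H^1(K_n;\g)$ be given by the cocycle that vanishes on $K'$ and sends $w_n$ to $Z$. It can be represented by a cochain that vanishes on $\N/K'\supset X$. So $\langle\eta\cup F\rangle$ depends only on the classes of $u$ and $v$ on $Y$. It is computed by integrating $\eta$ over the intersection of the two sweeps, that is, over the flow segments from $a_n$ to $b_n$. By Lemma \ref{lem:flux} it equals
\[
\pm\big\langle[Z,\varphi(a_n)],\,w_n\varphi^*(b_n)\big\rangle
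\]
plus terms of valuation at least $2\xi(w_n)-O(1)$. The displayed term has valuation $\xi(w_n)+O(1)$. Hence the class of $F$ is non-zero for $K_n$ when $n$ is large.
\end{proof}

We close the section by returning to complex values of $t$.

\begin{corollary}\label{cor:criterion}
The cover $N$, the class $\beta$ and a suitable character $\chi$ satisfy the hypotheses of Proposition \ref{prop:bif}.
\end{corollary}

\begin{proof}
Since $N$ is compact, $\Delta=\Delta(t,z,x)$ is defined over $\C(t)$. Over a Zariski open set of $(t,z)\in(\C^\times)^4$, which contains the generic point of the line $z=1$, the roots of $(t^\xi z^\alpha,\beta)$ are simple and form an unramified covering of degree $d$. Every component of this covering passes through one of the $x_i$. So there is a non-empty Zariski open set $\mathcal B$ over which all roots are simple and have non-zero twist.

Next we find unitary roots. The description of cohomology by $\Delta$, and Lemma \ref{lem:generic}, remain valid for all but finitely many complex $t$. Choose such a $t$ on the unit circle. By Proposition \ref{prop:K}(2) every unitary $z$ belongs to $\mathcal U$. By Lemma \ref{lem:index}, $\Delta(t,z,1)=0$ for some unitary $z$. By Lemma \ref{lem:generic}(3) the hypersurface $\Delta=0$ is smooth at this point.

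By duality and complex conjugation, the hypersurface is invariant under the antiholomorphic involution that fixes the unitary torus $(S^1)^5$. Near our point it is therefore the complexification of a real hypersurface in that torus. By Lemma \ref{lem:generic}(2), $\partial_x\Delta$ does not vanish identically on it. Hence there is a non-empty open set $\mathcal O\subset(S^1)^4$ of pairs $(t,z)$ that have a unitary root.

Laurent's theorem \cite{Laurent} says that the torsion points on a subvariety of an algebraic torus lie in finitely many torsion cosets contained in the subvariety. Apply it to the complement of $\mathcal B$, and to the closures in $(\C^\times)^5$ of the graphs of the roots and of their ratios. By Proposition \ref{prop:cover}(2), no component of these graphs is a coset. So the cosets they contain have dimension at most three.

It follows that there are finitely many proper closed subgroups of $(S^1)^4$ outside which every torsion point lies in $\mathcal B$ and has no root, or ratio of roots, of finite order. Points of order a power of two are dense. Choose one in $\mathcal O$, of order $n\ge4$, outside these subgroups, and let $\chi=t^\xi z^\alpha$. Its odd powers generate the same cyclic group, so they avoid the subgroups too.
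\end{proof}

\section{Certifying convexity and density}\label{sec:proof}

In this section we check that the connections just constructed have the properties claimed in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:four}]
By Corollary \ref{cor:criterion} and Proposition \ref{prop:bif}, there is a finite cover $M'$ with a flat connection $d+A$ such that $\|A\|_{C^1}$ and $\CS(A)\neq0$ are as small as we please. Let $\rho:\pi_1M'\to H$ be its holonomy, and let $\rho_0$ be the hyperbolic holonomy.

For $\rho_0$, parallel transport along the geodesic flow in the defining representation of $H$ has a dominated splitting into a line and a hyperplane. Its constants do not depend on the manifold. By the cone criterion, a dominated splitting persists when $\|A\|_{C^0}$ is below a universal threshold. So $\rho$ is projective Anosov (see \cite{BPS}), and in particular discrete and faithful.

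The Chern--Simons invariant of a representation in $\SL_k(\C)$ takes values in $\C/\Z$. It is invariant under conjugation and constant on components of the representation variety \cite{ChS}. Its values on $\rho$ and $\rho_0$ differ by $\pm\CS(A)/4\pi^2$, which is small and non-zero, hence not an integer. So the two representations lie in different components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $H=\SL_4(\R)$. The hyperboloid model gives a section of the flat $\R^4$-bundle over $M'$. It develops to a hypersurface that is transverse to the rays from the origin and curves strictly away from the origin. Both conditions are open in the 1-jet of the connection, uniformly in $M'$. So they also hold when the section is developed using $d+A$.

By Koszul's theorem \cite{Koszul} (see also \cite{CLTi}), an equivariant hypersurface with these two properties over a closed manifold defines a properly convex projective structure. Its holonomy is $\rho$. The Chern--Simons invariant of the holonomy is locally constant on the space of such structures, and it separates this structure from the hyperbolic one.

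By Mostow rigidity, the domain divided by $\rho(\pi_1M')$ is therefore not an ellipsoid. By theorems of Benoist \cite{Ben1,Ben2}, a domain divided by a word hyperbolic group is strictly convex, and a group dividing a strictly convex domain other than an ellipsoid is Zariski dense. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. \emph{Doc. Math.} 18 (2013).

\bibitem{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer. Spectral asymmetry and Riemannian geometry III. \emph{Math. Proc. Cambridge Philos. Soc.} 79 (1976).

\bibitem{ADLM} J. Audibert, S. Douba, G.-S. Lee and L. Marquis. Zariski-closures of linear reflection groups. arXiv:2504.01494.

\bibitem{BC} M. Baker and D. Cooper. A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds. \emph{J. Topol.} 1 (2008).

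\bibitem{Ballas} S. A. Ballas. Thin subgroups isomorphic to Gromov--Piatetski-Shapiro lattices. \emph{Pacific J. Math.} 309 (2020).

\bibitem{BDLM} S. A. Ballas, J. Danciger, G.-S. Lee and L. Marquis. Exotic real projective Dehn surgery space. Lecture by J. Danciger, Strasbourg, 2022.

\bibitem{BL} S. A. Ballas and D. D. Long. Constructing thin subgroups of $\SL(n+1,\R)$ via bending. \emph{Algebr. Geom. Topol.} 20 (2020).

\bibitem{Ben1} Y. Benoist. Automorphismes des c\^ones convexes. \emph{Invent. Math.} 141 (2000).

\bibitem{Ben2} Y. Benoist. Convexes divisibles I. In \emph{Algebraic groups and arithmetic}, Tata Inst. Fund. Res., 2004.

\bibitem{BiLe} G. D. Birkhoff and D. C. Lewis. On the periodic motions near a given periodic motion of a dynamical system. \emph{Ann. Mat. Pura Appl.} 12 (1934).

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.} 21 (2019).

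\bibitem{ChS} J. Cheeger and J. Simons. Differential characters and geometric invariants. In \emph{Geometry and topology}, Lecture Notes in Math. 1167, 1985.

\bibitem{CLT1} D. Cooper, D. D. Long and M. B. Thistlethwaite. Computing varieties of representations of hyperbolic 3-manifolds into $\SL(4,\R)$. \emph{Experiment. Math.} 15 (2006).

\bibitem{CLT2} D. Cooper, D. D. Long and M. B. Thistlethwaite. Flexing closed hyperbolic manifolds. \emph{Geom. Topol.} 11 (2007).

\bibitem{CLTi} D. Cooper, D. D. Long and S. Tillmann. Deforming convex projective manifolds. \emph{Geom. Topol.} 22 (2018).

\bibitem{HW} F. Haglund and D. T. Wise. Special cube complexes. \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{HP} M. Heusener and J. Porti. Infinitesimal projective rigidity under Dehn filling. \emph{Geom. Topol.} 15 (2011).

\bibitem{JM} D. Johnson and J. J. Millson. Deformation spaces associated to compact hyperbolic manifolds. In \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, 1987.

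\bibitem{Kap} M. Kapovich. Deformations of representations of discrete subgroups of $\SO(3,1)$. \emph{Math. Ann.} 299 (1994).

\bibitem{Kleiman} S. L. Kleiman. The transversality of a general translate. \emph{Compositio Math.} 28 (1974).

\bibitem{Koszul} J.-L. Koszul. D\'eformations de connexions localement plates. \emph{Ann. Inst. Fourier} 18 (1968).

\bibitem{Laurent} M. Laurent. \'Equations diophantiennes exponentielles. \emph{Invent. Math.} 78 (1984).

\bibitem{Lee} D. H. Lee. Zariski dense hyperbolic 3-manifold groups in $\SL(4,\Z)$. arXiv:2611.09051.

\bibitem{LM} Y. Liu and V. Markovic. Homology of curves and surfaces in closed hyperbolic 3-manifolds. \emph{Duke Math. J.} 164 (2015).

\bibitem{LR} D. D. Long and A. W. Reid. Constructing thin subgroups in $\SL(4,\R)$. \emph{Int. Math. Res. Not.} (2014).

\bibitem{Lus} G. Lusztig. Novikov's higher signature and families of elliptic operators. \emph{J. Differential Geom.} 7 (1972).

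\bibitem{Marden} A. Marden. The geometry of finitely generated Kleinian groups. \emph{Ann. of Math.} 99 (1974).

\bibitem{MM} Y. Matsushima and S. Murakami. On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds. \emph{Ann. of Math.} 78 (1963).

\bibitem{MST} D. Monclair, J.-M. Schlenker and N. Tholozan. Gromov--Thurston manifolds and anti-de Sitter geometry. arXiv:2310.12003.

\bibitem{Rag} M. S. Raghunathan. On the first cohomology of discrete subgroups of semisimple Lie groups. \emph{Amer. J. Math.} 87 (1965).

\bibitem{Ratner} M. Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} 63 (1991).

\bibitem{Riera} G. Riera. A formula for the Weil--Petersson product of quadratic differentials. \emph{J. Anal. Math.} 95 (2005).

\bibitem{Scott} P. Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} 17 (1978).

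\bibitem{Shah} N. A. Shah. Closures of totally geodesic immersions in manifolds of constant negative curvature. In \emph{Group theory from a geometrical viewpoint}, World Scientific, 1991.

\end{thebibliography}

\end{document}
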